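\documentclass{amsart}

\usepackage{amsfonts,amsmath,amsthm,amssymb,esint}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mB}{\mathbb{B}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\Om}{\Omega}
\newcommand{\De}{\Delta}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\p}{\partial}
\newcommand{\ot}{\otimes}
\newcommand{\sub}{\subseteq}
\newcommand{\larrow}{\longrightarrow}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newcommand{\beq}{\begin{equation}}
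\newcommand{\eeq}{\end{equation}}
\newcommand{\BPT}[1]{\medskip\noindent\textbf{Proof of Theorem \ref{#1}.}}
\newcommand{\BPP}[1]{\medskip\noindent\textbf{Proof of Proposition \ref{#1}.}}
\newcommand{\BPL}[1]{\medskip\noindent\textbf{Proof of Lemma \ref{#1}.}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\begin{document}

\title{Partial Regularity for the Vectorial $\infty$-Laplacian in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $u:\Om\sub\R^2\larrow\R^N$ be any limit of $p$-Harmonic Maps as $p\to\infty$. Such limits exist for all Lipschitz boundary data. We prove that $u$ is \emph{real analytic near every point at which it is differentiable with rank two}. These points form an open set, off which the Jacobian vanishes almost everywhere. On this set the convergence is smooth, $|Du|$ is locally constant, $u$ is Absolutely Minimizing, and it solves the complete $\infty$-Laplace system classically, together with a further equation which the formal derivation misses. The main ingredient is an estimate, uniform in $p$, for $p$-Harmonic Maps which are close to an injective linear map in the supremum norm. As an application we characterize the Stark $C^1$ immersions of planar domains, which decides a conjecture of Katzourakis in this class.
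\end{abstract}

\maketitle

\section{Introduction}\label{section1}

Let $\Om\sub\R^2$ be open, let $N\geq2$, and let $|P|$ denote the Euclidean norm on $\R^N\ot\R^2$. We study the regularity of the maps $u:\Om\larrow\R^N$ which are obtained when the \emph{supremal functional}
\beq\label{1.1}
E_\infty(u,\Om)\ :=\ \esssup_{\Om}|Du|
\eeq
is approximated by $L^p$ norms. Weak solutions of the corresponding system
\beq\label{1.2}
\Div\big(|Du|^{p-2}Du\big)\ =\ 0
\eeq
are the $p$-Harmonic Maps. We call $u$ a \emph{$p$-Harmonic Limit} on $\Om$ if there are $p_j\to\infty$ and $p_j$-Harmonic Maps $u_j$ such that
\beq\label{1.3}
\sup_j\|Du_j\|_{L^{p_j}(\Om)}<\infty,\qquad u_j\larrow u\ \text{ locally uniformly in }\Om.
\eeq
If $\Om$ is bounded and Lipschitz boundary values are prescribed, the solutions of the Dirichlet problem for \eqref{1.2} satisfy \eqref{1.3} along a subsequence, and the limit minimizes \eqref{1.1}. The construction by itself gives only Lipschitz continuity.

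The scalar problem goes back to Aronsson \cite{A1}. There the limit is the unique viscosity solution of the $\infty$-Laplacian (\cite{BDM,J}). In the plane it is $C^1$ by a theorem of Savin \cite{S} and $C^{1,\alpha}$ by Evans and Savin \cite{ESa}; see \cite{X} for recent work on its structure. In all dimensions it is everywhere differentiable (Evans and Smart \cite{ESm}), and $C^{1,\alpha}$ estimates are given in the recent preprint \cite{O}. This theory is built on the comparison principle, which is not available for maps.

In the vector case, Katzourakis \cite{K1} let $p\to\infty$ formally in \eqref{1.2} and found the \emph{$\infty$-Laplace system}
\beq\label{1.4}
\De_\infty u\ :=\ Du\ot Du:D^2u\ +\ |Du|^2[Du]^\bot\De u\ =\ 0,
\eeq
where $[Du]^\bot$ is the projection on the orthogonal complement of the range of $Du$. He observed that solutions split into phases according to the rank of $Du$, and he singled out the a priori assumption $u\in C^2$ as the main limitation of the theory. For $C^2$ solutions in the plane the phases were analysed in \cite{K2}. Sheffield and Smart \cite{SS} had found a related splitting for the operator norm, also under smoothness assumptions. The link between \eqref{1.4} and the variational problem has remained weak. The system has smooth solutions which do not minimize \cite{KS}, and its contracted form has $C^1$ solutions which are nowhere twice differentiable \cite{K1}. Generalized solutions were introduced in \cite{K3}, limits of \eqref{1.2} were studied numerically in \cite{KP}, and divergence systems with measure coefficients were related to $C^1$ minimizers in \cite{AK}. The closest results to ours are those of Katzourakis and Moser \cite{KM} and Moser \cite{Mos}, which extend work of Evans and Yu \cite{EY}. They pass to the limit in the normalized measures $|Du_j|^{p_j}dx$ and describe minimizers on the support of the limit measure. That measure sees only the highest level of $|Du|$, and it may be singular. We know of no earlier theorem which gives more than Lipschitz continuity on an open set for general vectorial $p$-Harmonic Limits.

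In Section \ref{section2} we state our main result, Theorem \ref{th1}. \emph{Every $p$-Harmonic Limit is real analytic near every point at which it is differentiable with rank two.} Hence there is an open set $\Om_2$, outside which the Jacobian of $u$ vanishes a.e., and on which $u$ is an analytic immersion. On $\Om_2$ we have
\beq\label{1.5}
D|Du|\ =\ 0,\qquad \Div\big(e^WDu\big)\ =\ 0
\eeq
for an analytic function $W$. System \eqref{1.5} implies \eqref{1.4} and is strictly stronger. So the formal derivation of \cite{K1} is justified on the whole two-dimensional phase, and the smoothness of this phase is a conclusion rather than an assumption. The theorem follows from Theorem \ref{th2}, which bounds all derivatives of $u$ and of $p\log|Du|$, uniformly in $p$, for a $p$-Harmonic Map which is uniformly close to an injective linear map.

Sections \ref{section3} and \ref{section4} deal with the main difficulty. The weight $|Du|^p$ may grow across a disc at a rate comparable to $p$, and no doubling property is known in advance. This is a real phenomenon: the maps $k^{-1}re^{ik\theta}$ are $p$-Harmonic Limits with weight $r^{k^2-1}$, and they tend to zero uniformly while their gradients stay above $1$. We show that a non-vanishing Jacobian prevents such growth. In Section \ref{section3} we use the Airy function $\psi$ of the stress-energy tensor. It is a subsolution of an equation close to the $1$-Laplacian, so its level lines are almost straight at small scales. Fast growth then produces a line along which $u$ has maximal slope, and this forces the Jacobian to vanish. In Section \ref{section4} a second Airy function, which lives in the target and is convex, spreads the resulting local bound over the whole disc. In the scalar planar theory, conjugate $p'$-Harmonic and least gradient functions play a role related to that of $\psi$ (see \cite{DU,X}).

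In Section \ref{section5} we pass from the bound on the weight to pointwise estimates. In Section \ref{section6} we show that for $C^1$ immersions of planar domains, Absolute Minimality, the Starkness of \cite{K1} and \eqref{1.5} are all equivalent. It was conjectured in \cite[Section 4]{K1} that Starkness characterizes the solutions of \eqref{1.4}. In this class one implication holds and the other fails, and \eqref{1.5} is the correct system. We end with examples which show that the exceptional set in Theorem \ref{th1} is needed.

\section{Partial Analyticity and Phase Decomposition of $p$-Harmonic Limits.}\label{section2}

\subsection{The Partial Regularity Theorem.}
We write $\mB_r(x)$ for open discs, $\mB_r=\mB_r(0)$, and $Ju=\det(Du^\top Du)^{1/2}$ for the Jacobian. The space $W^{1,\infty}_0(V)^N$ consists of the Lipschitz maps which vanish on $\p V$. A map $u$ is \emph{Absolutely Minimizing} on $\Om$ if $E_\infty(u,V)\leq E_\infty(u+g,V)$ for all open $V\subset\subset\Om$ and all $g\in W^{1,\infty}_0(V)^N$. For $p>2$, $p$-Harmonic Maps are $C^{1,\alpha}_{\loc}$ by Uhlenbeck's theorem \cite{U}, and hence smooth on $\{Du\neq0\}$. We use these two facts only qualitatively. Subsequences are not relabelled, and we often write $p$ for $p_j$.

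Given a locally Lipschitz map $u$, let $\Om_2$ be the set of $x\in\Om$ for which there exist $r_k\to0$ and a matrix $A$ of rank two with
\beq\label{2.1}
\frac{u(x+r_kz)-u(x)}{r_k}\ \larrow\ Az\qquad\text{uniformly for }z\in\mB_1.
\eeq
It contains every point at which $u$ is differentiable with rank two.

\begin{theorem}\label{th1}
Let $u:\Om\sub\R^2\larrow\R^N$ be a $p$-Harmonic Limit, with $u_j$ as in \eqref{1.3}. Then:
\begin{enumerate}
\item[(i)] The set $\Om_2$ is open, $u$ is a real analytic immersion on $\Om_2$, and $u_j\larrow u$ in $C^\infty_{\loc}(\Om_2)^N$.
\item[(ii)] There is a real analytic $W:\Om_2\larrow\R$ such that \eqref{1.5} holds on $\Om_2$. In particular, $\De_\infty u=0$ classically on $\Om_2$.
\item[(iii)] The map $u$ is Absolutely Minimizing on $\Om_2$. If $V$ is compactly contained in a component of $\Om_2$, then $u$ is the only minimizer of $E_\infty(\cdot,V)$ with its boundary values.
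\item[(iv)] $Ju=0$ a.e.\ on $\Om\setminus\Om_2$, and $\mH^2\big(u(\Om\setminus\Om_2)\big)=0$.
\end{enumerate}
\end{theorem}

Thus the image of $u$ is an immersed analytic surface up to an $\mH^2$-null set. The analytic phase is often forced by the data. If $N=2$ and $u$ is continuous on the closure of a bounded $\Om$, then by (iv) the set $u(\Om_2)$ contains almost every point about which the boundary values have non-zero degree.

Theorem \ref{th1} rests on the following estimate, which we prove in Sections \ref{section3}--\ref{section5}.

\begin{theorem}\label{th2}
Let $A\in\R^N\ot\R^2$ have rank two and let $L,\de>0$. There is $\e>0$ with the following property. If $p\geq1/\e$ and $u$ is $p$-Harmonic in $\mB_1$ with
\[
\|Du\|_{L^p(\mB_1)}\leq L,\qquad \sup_{x\in\mB_1}|u(x)-Ax|\leq\e,
\]
then $Du\neq0$ on $\mB_{3/4}$ and
\beq\label{2.2}
|Du-A|\,+\,|D^2u|\,+\,p\,\big|D\log|Du|\big|\ \leq\ \de\qquad\text{on }\mB_{3/4}.
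\eeq
Moreover, $|D^ku|+p\,|D^k\log|Du||\leq C(k,A)$ on $\mB_{1/2}$ for every $k\geq1$.
\end{theorem}

The bound $L$ may be much larger than $|A|$, and $Du$ is not assumed to be close to $A$ in any norm.

\subsection{The Differentiated System.}
Where $Du\neq0$, system \eqref{1.2} reads
\beq\label{2.3}
\De u+Du\,DW\ =\ 0,\qquad D\log|Du|\ =\ \si\,DW,
\eeq
with $W=(p-2)\log|Du|$ and $\si=1/(p-2)$. System \eqref{1.5} is the case $\si=0$.

\begin{lemma}\label{l1}
Let $(u,W)$ be a smooth solution of \eqref{2.3} with $0\leq\si\leq1$, and set $P=Du$. Then
\beq\label{2.4}
\begin{split}
\big(P^\top P+\si|P|^2I\big):D^2W\ &=\ |DP|^2-(\si+2\si^2)|P|^2|DW|^2,\\
\De P+P\,D^2W\ &=\ -D_iP\,D_iW.
\end{split}
\eeq
Suppose that on $\mB_1$ we have $|P|+|DP|+|DW|\leq K$ and the smaller singular value of $P$ is at least $1/K$. Then on every smaller disc all derivatives of $P$ and $W$ of positive order are bounded, independently of $\si$ and of the solution.
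\end{lemma}

\BPL{l1} The second equation is the derivative of the first one in \eqref{2.3}. We have $\frac12D|P|^2=\si|P|^2DW$, and so
\[
|P|^2\big(\si\De W+2\si^2|DW|^2\big)\ =\ \tfrac12\De|P|^2\ =\ |DP|^2+P:\De P.
\]
Inserting the formula for $\De P$ gives the first equation. Under the stated bounds this is a uniformly elliptic scalar equation for $W$, with Lipschitz coefficients and bounded right hand side. Interior $W^{2,4}$ estimates \cite{GT} apply first to $W-W(0)$ and then, by the second equation, to $P$. Schauder estimates, applied repeatedly in the same order, give the rest. \qed

\BPT{th1} Let $x\in\Om_2$, let $A$ be as in \eqref{2.1}, and let $L=1+2\sup_j\|Du_j\|_{L^{p_j}(\Om)}$. Let $\de$ be half the smaller singular value of $A$ and let $\e$ be given by Theorem \ref{th2}. Fix $r=r_k$ so that the error in \eqref{2.1} is below $\e/2$. Since $r^{-2/p_j}\to1$, the maps $z\mapsto(u_j(x+rz)-u(x))/r$ satisfy the hypotheses of Theorem \ref{th2} for all large $j$. Hence $u_j\to u$ smoothly near $x$, and $Du$ has rank two there. In particular $\Om_2$ is open.

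The functions $W_j=(p_j-2)\log|Du_j|$ satisfy \eqref{2.3}, so $DW_j$ converges locally smoothly on $\Om_2$ to $-(Du^\top Du)^{-1}Du^\top\De u$. After subtracting a constant on each component, $W_j$ converges to a function $W$, and $(u,W)$ solves \eqref{2.3} with $\si=0$. This is \eqref{1.5}. The tangential term of \eqref{1.4} equals $Du\,D(\frac12|Du|^2)$ and $\De u$ lies in the range of $Du$, so \eqref{1.4} holds. For $\si=0$, \eqref{2.4} is an analytic second order system for $(P,W)$. Its principal symbol is triangular, with determinant $|\xi|^{4N}|P\xi|^2\neq0$ for $\xi\neq0$. Smooth solutions of analytic elliptic systems are analytic by Morrey's theorem \cite{Mor}. This proves (i) and (ii).

Let $V$ be compactly contained in a component of $\Om_2$, on which $|Du|=c$. For $g\in W_0^{1,\infty}(V)^N$, \eqref{1.5} gives
\beq\label{2.5}
\int_Ve^W|Du+Dg|^2\ =\ c^2\int_Ve^W+\int_Ve^W|Dg|^2.
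\eeq
So $E_\infty(u+g,V)>c$ unless $g=0$. A general $V\subset\subset\Om_2$ meets finitely many components, and (iii) follows. Finally, (iv) follows from Rademacher's theorem and the area formula. \qed

\section{The Stress Function of a $p$-Harmonic Map - Discs of Controlled Energy.}\label{section3}

\subsection{The Stress Function.}
Let $p\geq4$, let $u$ be $p$-Harmonic in a disc, and set $m:=|Du|^p$. Since $u$ minimizes the $p$-energy locally, variations of the independent variable show that the continuous symmetric tensor
\[
|Du|^{p-2}Du^\top Du-\frac mp\,I
\]
is divergence free. In the plane, such a tensor is the cofactor matrix of a Hessian; this is Airy's classical representation. Hence there is $\psi\in C^2$, unique up to an affine function, with
\beq\label{3.1}
D^2\psi\ =\ \Big(1-\frac1p\Big)m\,I-|Du|^{p-2}Du^\top Du.
\eeq
We call $\psi$ a \emph{stress function} of $u$. It satisfies
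\beq\label{3.2}
\De\psi=\Big(1-\frac2p\Big)m,\qquad -\frac mp\,I\ \leq\ D^2\psi\ \leq\ \Big(1-\frac1p\Big)m\,I.
\eeq
In general $\psi$ is not convex. The next lemma is the substitute.

\begin{lemma}\label{l2}
Set $\ell:=|D\psi|^{1/p}$ and $X:=|D\psi|^{\frac2p-1}D\psi$, with $X=0$ where $D\psi=0$. Then $X\in W^{1,1}_{\loc}$, $|X|=\ell^2$, and $\omega:=\Div X$ satisfies a.e.
\beq\label{3.3}
\omega\geq0,\qquad m\leq2p\,\ell^{p-2}\omega,\qquad|D(\ell^2)|\leq4\omega.
\eeq
\end{lemma}

\BPL{l2} For $t>0$ put $\rho=(t^2+|D\psi|^2)^{1/2}$ and $X_t=\rho^{\frac2p-1}D\psi$. By \eqref{3.2},
\[
\Div X_t\ =\ \Big(1-\frac2p\Big)\rho^{\frac2p-1}\Big(m-\frac{D^2\psi:D\psi\ot D\psi}{\rho^2}\Big)\ \geq\ \frac1{2p}\,m\,\rho^{\frac2p-1}.
\]
As $t\to0$, $X_t\to X$ locally uniformly. Testing with a cut-off function and using monotone convergence, we see that $m=0$ a.e.\ on $\{D\psi=0\}$ and that $m|D\psi|^{\frac2p-1}$ is locally integrable. A multiple of this function dominates $|DX_t|$. Hence $X\in W^{1,1}_{\loc}$ and $2p\,\omega\geq m|D\psi|^{\frac2p-1}$. It remains to note that $|D(\ell^2)|\leq\frac2p\,m|D\psi|^{\frac2p-1}$. \qed

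\subsection{A Non-Vanishing Jacobian Limits the Growth of the Energy.}
The following is the central step of the paper.

\begin{proposition}\label{pr1}
Given $L\geq1$ and $0<\la<1$, there is $\de>0$ with the following property. Let $p\geq1/\de$, let $u$ be $p$-Harmonic in $\mB_1$ with a stress function $\psi$, and suppose that
\beq\label{3.4}
\int_{\mB_1}\big(m+|D\psi|\big)\leq L^p,\qquad\big|\{Ju\geq\la\}\cap\mB_{1/2}\big|\geq\la.
\eeq
Then there is a disc $\mB_{4r}(y)\sub\mB_1$ with $r\geq\de$ such that
\beq\label{3.5}
\int_{\mB_{4r}(y)}m\ \leq\ \frac1\de\int_{\mB_r(y)}|D\psi|.
\eeq
\end{proposition}

\BPP{pr1} Suppose that the assertion fails for $\de=\de_j\to0$, with counterexamples $u_j$, $\psi_j$, $p_j$.

\step{Step 1: choice of the centres.} By \eqref{3.4} and H\"older's inequality, $\int_{\mB_1}\ell_j^2\leq\pi L^2$. Since $\omega_j=\Div X_j\geq0$, this gives $\int_{\mB_{3/4}}\omega_j\leq CL^2$. For large $j$ the set
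\[
G_j:=\big\{x\in\mB_{1/2}:\ Ju_j(x)\geq\la,\ |Du_j(x)|\leq2L\big\}
\]
has measure at least $\la/2$. We claim that for some $M$ independent of $j$ there are $x_j\in G_j$ such that, for all $0<r<\frac14$,
\beq\label{3.6}
\ell_j(x_j)\leq M,\qquad\fint_{\mB_r(x_j)}\omega_j\leq M,\qquad|G_j\cap\mB_r(x_j)|\geq\frac{|\mB_r|}M.
\eeq
The first two conditions fail on a set of measure at most $C/M$, by Chebyshev's inequality and the maximal theorem. By Besicovitch's theorem, the points of $G_j$ which violate the third can be covered, with bounded overlap, by discs in which $G_j$ has density less than $1/M$. So they too have measure at most $C/M$, and the claim follows.

The functions $m_j$ and $\ell_j$ are continuous, so \eqref{3.3} and \eqref{3.6} give
\[
\la^{p/2}\ \leq\ m_j(x_j)\ \leq\ 2pM\,\ell_j(x_j)^{p-2}.
\]
Hence $D\psi_j(x_j)\neq0$, and we may assume that $\ell_j(x_j)\to\ell_0\in(0,\infty)$.

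\step{Step 2: choice of the scales.} For $-1<a<1$, define the quantile $Q=Q_j(a,r)$ by
\[
\big|\{\psi_j<Q\}\cap\mB_r(x_j)\big|\ \leq\ \big|\{z\in\mB_r:\ z_2<ar\}\big|\ \leq\ \big|\{\psi_j\leq Q\}\cap\mB_r(x_j)\big|.
\]
It is unique because $\psi_j$ is continuous. Set
\[
b_j(r):=Q_j(-\tfrac14,r)-Q_j(-\tfrac12,r),\qquad\rho_j:=\sqrt{\de_j}.
\]
As $r\to0$ we have $b_j(r)/r\to|D\psi_j(x_j)|/4$. So the supremum of $b_j(r)/\sqrt r$ over $0<r\leq\rho_j$ is finite and positive. Choose $r_j\leq\rho_j$ at which at least half of this supremum is attained, write $b_j=b_j(r_j)$, and define
\begin{gather*}
\tilde\psi_j(z):=\frac{\psi_j(x_j+r_jz)-Q_j(-\frac14,r_j)}{b_j},\qquad\Lambda_j:=\Big(\frac{b_j}{r_j^2}\Big)^{1/p},\\
\tilde u_j(z):=\frac{u_j(x_j+r_jz)-u_j(x_j)}{r_j\Lambda_j},\qquad\tilde m_j:=|D\tilde u_j|^p.
\end{gather*}
Then $\tilde u_j$ is $p$-Harmonic on discs which exhaust $\R^2$, with stress function $\tilde\psi_j$. The quantiles $\tilde Q_j$ of $\tilde\psi_j$ on discs centred at the origin satisfy
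\beq\label{3.7}
\begin{gathered}
\tilde Q_j(-\tfrac14,1)=0,\qquad\tilde Q_j(-\tfrac12,1)=-1,\\
\tilde Q_j(-\tfrac14,s)-\tilde Q_j(-\tfrac12,s)\leq2\sqrt s\quad\text{ for }0<s\leq\rho_j/r_j.
\end{gathered}
\eeq

\step{Step 3: the level lines become straight.} Let $\hat\ell_j(z)=\ell_j(x_j+r_jz)$ and $\hat X_j(z)=X_j(x_j+r_jz)$. By \eqref{3.3} and \eqref{3.6}, both $\Div\hat X_j$ and $D(\hat\ell_j^2)$ tend to $0$ in $L^1_{\loc}(\R^2)$. Poincar\'e's inequality, summed over dyadic discs, gives $\fint_{\mB_r(x_j)}|\ell_j^2-\ell_j^2(x_j)|\leq CMr$. Therefore
\beq\label{3.8}
\hat\ell_j^2\larrow\ell_0^2\quad\text{in }W^{1,1}_{\loc}(\R^2),\text{ and hence in }L^2_{\loc}(\R^2).
\eeq
Let $f$ be smooth, bounded and non-decreasing. The field $\hat X_j$ has length $\hat\ell_j^2$ and points along $D\tilde\psi_j$, so $\hat\ell_j^2|D(f(\tilde\psi_j))|=\hat X_j\cdot D(f(\tilde\psi_j))$. Integration by parts shows that, for every test function $\eta\geq0$,
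\beq\label{3.9}
\int\eta\,\big|D\big(\hat\ell_j^2f(\tilde\psi_j)\big)\big|\ \leq\ -\int f(\tilde\psi_j)\,\hat X_j\cdot D\eta\ +\ o(1).
\eeq
Take $f=\arctan$. By compactness in $BV$, along a subsequence $\arctan\tilde\psi_j\to w$ a.e., and $\hat X_j/\ell_0^2\wto Y$ in $L^2_{\loc}$, where $|Y|\leq1$ and $\Div Y=0$. If $\phi\in BV$ has compact support and $\eta=1$ near that support, then
\[
\int\eta\,|Dw|\ \leq\ -\int w\,Y\cdot D\eta\ =\ -\int(w+\phi)\,Y\cdot D\eta\ \leq\ \int\eta\,|D(w+\phi)|.
\]
Thus $w$ is a function of least gradient on $\R^2$. By \cite[Theorem 1]{BDG}, its superlevel sets locally minimize perimeter in $\R^2$. So each of them is empty, the whole plane, or a half-plane. They are nested, and after a rotation of the coordinates we obtain
\[
\tilde\psi_j(z)\larrow h(z_2)\ \text{ a.e.},\qquad h:\R\larrow[-\infty,\infty]\ \text{ non-decreasing}.
\]
By the definition of the quantiles, it follows that
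\beq\label{3.10}
h\big((as)^-\big)\ \leq\ \liminf_{j\to\infty}\tilde Q_j(a,s)\ \leq\ \limsup_{j\to\infty}\tilde Q_j(a,s)\ \leq\ h\big((as)^+\big).
\eeq

\step{Step 4: the energy is bounded on a half-plane.} By \eqref{3.7} and \eqref{3.10} with $s=1$, we have $h\leq0$ on $(-\infty,-\frac14)$ and $h\geq-1$ on $(-\frac12,\infty)$. With $s=\frac34$ we get
\[
h\big((-\tfrac3{16})^-\big)\ \leq\ 2+h\big((-\tfrac38)^+\big)\ \leq\ 2.
\]
Let $H:=\{z_2<-\frac3{16}\}$. Apply \eqref{3.9} with an $f$ such that $f=0$ on $(-\infty,2]$ and $f(3)=1$. Since $f(\tilde\psi_j)\to0$ a.e.\ in $H$, we find that $\hat\ell_j^2f(\tilde\psi_j)\to0$ in $W^{1,1}_{\loc}(H)$. Let $\mB_{2s}(z)\subset\subset H$. By Fubini's theorem and \eqref{3.8}, there are circles $\p\mB_{s_j}(z)$, $s<s_j<2s$, on which $\hat\ell_j^2f(\tilde\psi_j)$ and $\hat\ell_j^2-\ell_0^2$ tend to zero in $W^{1,1}$, and hence uniformly. For large $j$ we have $\tilde\psi_j<3$ on these circles, and also inside them because $\tilde\psi_j$ is subharmonic.

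So the subharmonic functions $\tilde\psi_j$ are locally uniformly bounded above in $H$, and they do not tend to $-\infty$. Such a sequence is compact in $L^1_{\loc}(H)$ (\cite[Theorem 4.1.9]{H}). Hence $\tilde\psi_j\to h(z_2)$ in $L^1_{\loc}(H)$. By \eqref{3.2}, $\tilde m_j$ and $D^2\tilde\psi_j$ are bounded in $L^1_{\loc}(H)$, and
\beq\label{3.11}
\tilde m_j\,dz\ \wto\ \mu:=dz_1\ot h'',\qquad D\tilde\psi_j\larrow h'(z_2)\,e_2\ \text{ in }L^1_{\loc}(H).
\eeq
In particular $h$ is finite and convex on $(-\infty,-\frac3{16})$. Now \eqref{3.10} gives $h(-\frac14)=0$ and $h(-\frac12)=-1$. Hence $h'\geq4$ on the strip $S:=\{-\frac14<z_2<-\frac3{16}\}$.

\step{Step 5: the measure $\mu$ is not zero.} Fix a disc $\mB_{4s}(z)\subset\subset S$. By \eqref{3.11}, for large $j$,
\[
\int_{\mB_{4s}(z)}\tilde m_j\ \leq\ C\int_{\mB_s(z)}|D\tilde\psi_j|.
\]
In the original variables this is \eqref{3.5} for a disc of radius $sr_j$, with $C/r_j$ in place of $1/\de$. If $r_j\geq c\rho_j=c\sqrt{\de_j}$ along a subsequence, then eventually $sr_j\geq\de_j$ and $C/r_j\leq1/\de_j$, contrary to the choice of $u_j$. Therefore $\rho_j/r_j\to\infty$. By \eqref{3.7} and \eqref{3.10},
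\[
h(-s/4)-h(-s/2)\leq2\sqrt s\qquad\text{for all }s\geq1.
\]
So $h$ is not affine on $(-\infty,-\frac3{16})$, that is, $\mu\neq0$.

\step{Step 6: the limit map is $1$-Lipschitz on the whole plane.} We have $\hat\ell_j=\Lambda_jr_j^{1/p}|D\tilde\psi_j|^{1/p}$, and $|D\tilde\psi_j|^{1/p}\to1$ locally in measure on $S$. By \eqref{3.8}, $\Lambda_jr_j^{1/p}\to\ell_0$, and so $\liminf\Lambda_j\geq\ell_0$. Let $E\sub\mB_R$ be measurable. By \eqref{3.3}, \eqref{3.6} and H\"older's inequality,
\[
\Lambda_j^3\int_E|D\tilde u_j|^3\ \leq\ \big(2pM|\mB_R|\big)^{\frac3p}\Big(\int_E\hat\ell_j^{\,\frac{3(p-2)}{p-3}}\Big)^{1-\frac3p}.
\]
Since $\hat\ell_j\to\ell_0$ in $L^4_{\loc}$, we obtain
\beq\label{3.12}
\limsup_{j\to\infty}\int_E|D\tilde u_j|^3\ \leq\ |E|.
\eeq
Along a subsequence, $\tilde u_j\to\tilde u$ locally uniformly and weakly in $W^{1,3}_{\loc}(\R^2)^N$, and $|D\tilde u|\leq1$ a.e.

\step{Step 7: the limit map has rank one.} Let $\tilde F_j=|D\tilde u_j|^{p-2}D\tilde u_j$. By Young's inequality, $|\tilde F_j|\leq\tilde m_j+1/p$. By \eqref{3.1},
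\[
|D\tilde u_j|^{p-2}|D_2\tilde u_j|^2\ =\ D^2_{11}\tilde\psi_j+\tilde m_j/p.
\]
The left side is non-negative and the right side tends to zero in distributions on $H$. Hence both tend to zero in $L^1_{\loc}(H)$. Since $|D\tilde u_j|^{p-2}\leq\tilde m_j+1$, the Cauchy-Schwarz inequality gives $\tilde F_je_2\to0$ in $L^1_{\loc}(H)$. Let $\beta$ be a weak limit of the measures $\tilde F_je_1\,dz$ on $H$. Then $|\beta|\leq\mu$, and $D_1\beta=0$ because $\Div\tilde F_j=0$. Thus $\beta=\xi(z_2)\mu$ with $|\xi|\leq1$.

We test the equation with $\eta\tilde u_j$, where $\eta\in C^1_c(H)$, pass to the limit, and integrate by parts on each horizontal line:
\[
\int\eta\,d\mu\ =\ -\lim_{j\to\infty}\int\tilde u_j\cdot\tilde F_jD\eta\ =\ -\int\xi\cdot\tilde u\,D_1\eta\,d\mu\ =\ \int\eta\,\xi\cdot D_1\tilde u\,d\mu.
\]
Since $\mu\neq0$, there are a height $y$ and a vector $\xi$, $|\xi|\leq1$, such that $\xi\cdot\tilde u(t,y)=t+c$ for all $t\in\R$. We finish with the argument used for scalar blow-ups in \cite{CE}. For every $z\in\R^2$,
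\[
|\xi\cdot\tilde u(z)-t-c|\ \leq\ |z-(t,y)|,
\]
and letting $t\to\pm\infty$ gives $\xi\cdot\tilde u(z)=z_1+c$. As $|D\tilde u|\leq1$, this forces $|\xi|=1$ and $D\tilde u\equiv\xi\ot e_1$. By \eqref{3.12} and uniform convexity, $D\tilde u_j\to\xi\ot e_1$ strongly in $L^3(\mB_1)$. But by \eqref{3.6},
\[
J\tilde u_j\ \geq\ \frac{\la}{4L^2}\,|D\tilde u_j|^2
\]
on a subset of $\mB_1$ of measure at least $\pi/M$. This is a contradiction. \qed

\section{Equidistribution of the Energy near Injective Linear Maps.}\label{section4}

In this section and the next one we fix $L\geq1$ and a matrix $A$ of rank two. We consider $p_j$-Harmonic Maps $u_j$ on $\mB_1$ such that
\beq\label{4.1}
p_j\to\infty,\qquad\|Du_j\|_{L^{p_j}(\mB_1)}\leq L,\qquad u_j\larrow Ax\ \text{ uniformly on }\mB_1.
\eeq
As before, $m_j=|Du_j|^{p_j}$. Our aim is the following.

\begin{proposition}\label{pr2}
Let $c_j=\fint_{\mB_{1/2}}m_j$. Then $m_j/c_j$ is bounded in $L^1_{\loc}(\mB_1)$.
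\end{proposition}

Note that $c_j>0$ for large $j$, since $A\neq0$.

\subsection{Limits of the Energy Measures.}
We first identify the limit wherever a bound is available. The mechanism is the ellipticity of the divergence along injective matrices (cf.\ \cite{DR}).

\begin{lemma}\label{l3}
Let $V\sub\mB_1$ be open and connected, let $c_j>0$ be any numbers, and suppose that $c_j^{-1}m_j\,dx\wto\mu$ as Radon measures on $V$. Then $\mu=c\,dx$ for a constant $c\geq0$. If $c>0$, then $c_j^{1/p_j}\to|A|$, and the maps $v_j=c_j^{-1/p_j}u_j$ and the fields $F_j=|Dv_j|^{p-2}Dv_j$ satisfy
\beq\label{4.2}
F_j\,dx\wto c\,\frac A{|A|}\,dx,\qquad F_j-|F_j|\frac A{|A|}\larrow0\ \text{ in }L^1_{\loc}(V).
\eeq
\end{lemma}

\BPL{l3} By H\"older's inequality, $\limsup\int_E|Dv_j|^3\leq|E|$ for $E\subset\subset V$. Hence $\liminf c_j^{1/p_j}\geq|A|$. Along a subsequence $v_j\to Bx$ uniformly, where $B=\theta A$, $\theta\geq0$ and $|B|\leq1$. Since $|F_j|\leq m_j/c_j+1/p$, we may assume that $F_j\,dx\wto F$, with $|F|\leq\mu$ and $\Div F=0$. Testing the equation with $\eta v_j$ gives
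\[
\int\eta\,d\mu\ =\ -\int(Bx\ot D\eta):dF\ =\ \int\eta\,B:dF.
\]
Thus $\mu=B:F$. If $\mu\neq0$, this is possible only if $|B|=1$ and $F=B\mu$. Then $0=\Div F=B\,D\mu$, and $D\mu=0$ because $B$ is injective. Moreover, the non-negative functions $|F_j|-F_j:B$ tend to zero in $L^1_{\loc}(V)$, and
\[
\big|F_j-|F_j|B\big|^2\ =\ 2|F_j|\big(|F_j|-F_j:B\big).
\]
The Cauchy-Schwarz inequality yields \eqref{4.2}. The limits do not depend on the subsequence. \qed

\begin{lemma}\label{l4}
Let $c_j>0$ be any numbers. The set of points of $\mB_1$ which have a neighbourhood on which $m_j/c_j$ is bounded in $L^1$ is convex.
\end{lemma}

\BPL{l4} Fix two such points and a disc $\mB_\rho$, $\rho<1$, which contains them. Put
\[
y_j=(A^\top A)^{-1}A^\top u_j,\qquad w_j=u_j-Ay_j,\qquad a_j=|Du_j|^{p-2}.
\]
Then $y_j\to x$ and $w_j\to0$ uniformly, and $\Div(a_jDy_j)=0$, $\Div(a_jDw_j)=0$. For Borel sets $E\sub\mB_\rho$ define
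\[
\Sigma_j(E):=\int_{y_j^{-1}(E)}a_j\,Dy_j\,Dy_j^\top.
\]
If $j$ is large and $\phi\in C^\infty_c(\mB_\rho)^2$, then $\phi\circ y_j$ has compact support in $\mB_1$. Using it as a test function, we get $\Div\Sigma_j=0$. Since $\Sigma_j$ is symmetric and non-negative, it is the cofactor matrix of $D^2\Psi_j$ for a \emph{convex} function $\Psi_j$ on $\mB_\rho$. For open sets $K\subset\subset K'\subset\subset\mB_\rho$ and large $j$, we have
\beq\label{4.3}
\De\Psi_j(K)\leq C\int_{K'}m_j,\qquad\int_Km_j\leq C\,\De\Psi_j(K').
\eeq
The first inequality is clear, as $\De\Psi_j$ is the trace of $\Sigma_j$. For the second, choose $\chi\in C_c^\infty(K')$ equal to $1$ near $\overline K$, and test the equation for $w_j$ with $\chi(y_j)^2w_j$. This gives
\[
\int a_j\,\chi(y_j)^2|Dw_j|^2\ \leq\ 4\int a_j|w_j|^2|D(\chi\circ y_j)|^2\ \leq\ C\,\De\Psi_j(K'),
\]
and it remains to use $m_j\leq Ca_j(|Dy_j|^2+|Dw_j|^2)$.

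By \eqref{4.3}, there are small discs $\mathcal D_1,\mathcal D_2$ about the two points such that $D^2\Psi_j$ has mass at most $Cc_j$ on the doubled discs. By Poincar\'e's inequality and convexity, the supporting affine functions $l_{j,i}$ of $\Psi_j$ at the centres satisfy
\[
0\leq\Psi_j-l_{j,i}\leq Cc_j\qquad\text{on }\mathcal D_i,\quad i=1,2.
\]
We may assume that $l_{j,1}=0$. Let $d_j=c_j+\sup_{\mathcal D_2}|l_{j,2}|$ and let $V$ be the convex hull of $\mathcal D_1\cup\mathcal D_2$. Then $0\leq\Psi_j\leq Cd_j$ on $V$. By \eqref{4.3}, $m_j/d_j$ is bounded in $L^1_{\loc}(V)$. So it suffices to show that $d_j/c_j$ is bounded.

If it is not, then along a subsequence $c_j/d_j\to0$ and $\Psi_j/d_j\to\Psi$ locally uniformly in $V$. The limit vanishes on $\mathcal D_1$ and is a non-zero affine function on $\mathcal D_2$. Every weak limit of $m_j/d_j$ vanishes near the first point, and hence on all of $V$ by Lemma \ref{l3}. By \eqref{4.3}, $\Psi$ is harmonic in $V$. Since it vanishes on $\mathcal D_1$, it vanishes identically, which is a contradiction. \qed

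\subsection{The Global Bound.}
We now combine the two lemmas with Proposition \ref{pr1}.

\BPP{pr2} Choose the stress functions so that $D\psi_j$ has mean zero on $\mB_{1/4}$. By \eqref{3.2} and Poincar\'e's inequality,
\beq\label{4.4}
\int_V|D\psi_j|\ \leq\ C(V)\int_Vm_j
\eeq
for every convex open $V$ with $\mB_{1/4}\sub V\sub\mB_1$. We claim that, given any subsequence and any disc $\mathcal D\subset\subset\mB_1$, there are a further subsequence and a disc inside $\mathcal D$ on which $m_j/c_j$ is bounded in $L^1$.

Let $y_j$ be as in the previous proof. Then $y_j\wto x$ in $W^{1,4}$, so $\det Dy_j\wto1$ in $L^2$. Also $|\det Dy_j|\leq CJu_j$, and $Ju_j$ is bounded in $L^2$. Together with \eqref{4.4}, this shows that after rescaling $\mathcal D$ to the unit disc, \eqref{3.4} holds for large $j$, with $2L$ in place of $L$ and a fixed $\la>0$. Apply Proposition \ref{pr1} and pass to a subsequence along which the discs converge. We obtain a fixed disc $\mB_{2r}(y)\sub\mathcal D$ such that
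\[
\int_{\mB_{2r}(y)}m_j\ \leq\ Cd_j,\qquad d_j:=\int_{\mB_r(y)}|D\psi_j|.
\]
Suppose that $d_j/c_j\to\infty$ along a subsequence. By Lemma \ref{l4}, $m_j/d_j$ is locally bounded in $L^1$ on the convex hull of $\mB_{1/2}\cup\mB_{2r}(y)$. It tends to zero on $\mB_{1/2}$, and so by Lemma \ref{l3} it tends to zero locally on this hull. Now \eqref{4.4}, applied on the convex hull of $\mB_{1/4}\cup\mB_r(y)$, gives $d_j=o(d_j)$, which is absurd. Hence $d_j\leq Cc_j$, and the claim is proved.

Given $\rho<1$, choose finitely many small discs such that the convex hull of any selection of one point from each contains $\overline{\mB}_\rho$. By the claim and Lemma \ref{l4}, every subsequence has a further subsequence along which $\int_{\mB_\rho}m_j/c_j$ is bounded. Hence the whole sequence is bounded. \qed

\section{Pointwise Estimates Uniform in $p$.}\label{section5}

\subsection{Second Order Energy Estimates.}
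Let $u$ be $p$-Harmonic, $p\geq3$, and let $F=|Du|^{p-2}Du$. Put $e=|Du|^{p-2}|D^2u|^2$ on $\{Du\neq0\}$ and $e=0$ elsewhere. Part (a) below is a known type of estimate (cf.\ \cite{EY,KM}). We include the proof because the constant must not depend on $p$.

\begin{lemma}\label{l5}
{\rm(a)} For every test function $\eta$, $\ \int\eta^2e\leq36\int|Du|^p|D\eta|^2$.

{\rm(b)} If $\mB_r(x)$ is compactly contained in the domain and $Du\neq0$ on $\p\mB_r(x)$, then for every constant matrix $P_0$,
\[
\int_{\mB_r(x)}e\ \leq\ \int_{\p\mB_r(x)}|DF|\,|Du-P_0|.
\]
\end{lemma}

\BPL{l5} On $\{Du\neq0\}$ define $\Xi_i=D_kF_{\alpha i}\,D_ku_\alpha$. With $W$ as in \eqref{2.3},
\beq\label{5.1}
D_kF\ =\ |Du|^{p-2}\big(D_kDu+Du\,D_kW\big).
\eeq
Hence $\Div\Xi=D_kF:D_kDu\geq e$, and
\[
\Xi\,=\,|Du|^{p-2}\big(|Du|\,D|Du|+Du^\top Du\,DW\big)\,=\,|Du|^{p-2}\big(|Du|\,D|Du|-Du^\top\De u\big).
\]
The first expression shows that $\Xi\cdot D|Du|\geq0$, and the second that $|\Xi|\leq3|Du|^{p-1}|D^2u|$. Let $\gamma$ be a smooth non-decreasing function of $|Du|$, with values in $[0,1]$, which vanishes when $|Du|$ is small. Then $\gamma\Xi$ is smooth on the whole domain and $\Div(\gamma\Xi)\geq\gamma e$. Multiplying by $\eta^2$, using the Cauchy-Schwarz inequality and letting $\gamma$ increase to $1$, we get (a). For (b), integrate over the disc. Differentiating the identity $\int_{\p\mB_r(x)}Fn=0$ with respect to $x$ shows that $\int_{\p\mB_r(x)}D_kF\,n=0$. So we may subtract $P_0$ from $Du$ in the boundary term. \qed

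\subsection{Smooth Convergence.}
We can now complete the proof of the uniform estimate.

\BPT{th2} The bounds on higher derivatives follow from \eqref{2.2} and Lemma \ref{l1}, since we may assume that $\de$ is small in terms of $A$. To prove \eqref{2.2}, it suffices to show that under \eqref{4.1}
\beq\label{5.2}
Du_j\to A,\quad D^2u_j\to0,\quad DW_j\to0\qquad\text{locally uniformly in }\mB_1,
\eeq
where $W_j=(p_j-2)\log|Du_j|$. By Proposition \ref{pr2}, Lemma \ref{l3} applies with $V=\mB_1$, $c_j=\fint_{\mB_{1/2}}m_j$ and $c=1$. Replacing $u_j$ by $c_j^{-1/p_j}u_j$ and $A$ by $A/|A|$, we may assume that $|A|=1$, that $m_j$ is bounded in $L^1_{\loc}$, and that \eqref{4.2} holds for $F_j=|Du_j|^{p-2}Du_j$. By Lemma \ref{l5}(a), $e_j$ is bounded in $L^1_{\loc}$.

Let $2\kappa$ be the smaller singular value of $A$, and let $\mathcal K$ be the cone of non-zero matrices $P$ whose smaller singular value is at least $\kappa|P|$. Where $F_j\in\mathcal K$, \eqref{2.3} gives $\kappa|Du_j||DW_j|\leq|\De u_j|$. So by \eqref{5.1},
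\beq\label{5.3}
|DF_j|\ \leq\ C|Du_j|^{p-2}|D^2u_j|\qquad\text{on }\{F_j\in\mathcal K\}.
\eeq

\step{Step 1: $F_j\to A$ in $L^1_{\loc}$.} Let $\Phi\geq0$ be a positively $1$-homogeneous function on matrices, smooth away from $0$, with $\Phi(A)=1$ and $\Phi=0$ off $\mathcal K$. By \eqref{5.3}, $|D\Phi(F_j)|\leq C(e_j+m_j+1)$ on $\{Du_j\neq0\}$. The function $\Phi(F_j)$ is continuous and vanishes off this set, so it is bounded in $W^{1,1}_{\loc}$. Since $\Phi$ is Lipschitz, \eqref{4.2} shows that $\Phi(F_j)-|F_j|\to0$ in $L^1_{\loc}$ and that $|F_j|\wto1$. By Rellich's theorem $|F_j|\to1$ in $L^1_{\loc}$, and the assertion follows from \eqref{4.2}.

\step{Step 2: $e_j\to0$ in $L^1_{\loc}$.} Fix $\tau>0$ so small that $|P-A|\leq2\tau$ implies $P\in\mathcal K$ and $\frac12\leq|P|\leq2$. On the set $\{|F_j-A|\leq2\tau\}$ we have
\[
|DF_j|^2+|D^2u_j|^2\leq Ce_j,\qquad|Du_j-A|\leq C|F_j-A|.
\]
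The function $Z_j:=\min\{|F_j-A|,2\tau\}$ is therefore locally Lipschitz, with $|DZ_j|^2\leq Ce_j$. If $Z_j<2\tau$ on a circle $\p\mB_r(x)$, we apply Lemma \ref{l5}(b) twice, first with $P_0=A$ and then with $P_0$ a value of $Du_j$ on the circle. We obtain
\beq\label{5.4}
\int_{\mB_r(x)}e_j\leq C\sup_{\p\mB_r(x)}Z_j\ \Big(r\int_{\p\mB_r(x)}e_j\Big)^{\frac12},\qquad\int_{\mB_r(x)}e_j\leq Cr\int_{\p\mB_r(x)}e_j.
\eeq
Given $\rho<\rho'<1$, Step 1 provides radii $s_j\in(\rho,\rho')$ such that $\int_{\p\mB_{s_j}}e_j\leq C$ and $\int_{\p\mB_{s_j}}Z_j\to0$. Then $Z_j\to0$ uniformly on these circles, and the first inequality in \eqref{5.4} gives $\int_{\mB_\rho}e_j\to0$.

\step{Step 3: $F_j\to A$ locally uniformly.} We use Morrey's argument of decay on circles. Let $x_j\in\overline{\mB}_\rho$ be arbitrary, let $R=(1-\rho)/2$, and set
\[
\mathcal E_j(r)=\int_{\mB_r(x_j)}e_j,\qquad\bar Z_j(r)=\fint_{\p\mB_r(x_j)}Z_j.
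\]
Then $\mathcal E_j(R)\to0$, and there are $R_j\in(R/2,R)$ with $\bar Z_j(R_j)\to0$. Let $j$ be so large that $\mathcal E_j(R)\leq\tau^2$ and $\bar Z_j(R_j)<\tau$. Let $t_j\geq0$ be the least number such that $\bar Z_j<\tau$ on $(t_j,R_j]$. For a.e.\ $r$ in this interval,
\[
\mathcal E_j(r)\ \leq\ C_0\,r\,\mathcal E_j'(r),
\]
with $C_0$ independent of $j$. Indeed, if $Z_j<2\tau$ on the circle of radius $r$, this is \eqref{5.4}. Otherwise $Z_j$ oscillates by at least $\tau$ on that circle, and then $\mathcal E_j(r)\leq\tau^2\leq Cr\,\mathcal E_j'(r)$. It follows that $\mathcal E_j(r)\leq(r/R_j)^{1/C_0}\mathcal E_j(R_j)$ on $(t_j,R_j]$. Moreover, $|\bar Z_j(r')-\bar Z_j(r)|\leq C\mathcal E_j(r)^{1/2}$ whenever $r/2\leq r'\leq r$. Summing over dyadic radii, we get
\[
\bar Z_j(r)\ \leq\ \bar Z_j(R_j)+C\,\mathcal E_j(R_j)^{1/2}\qquad\text{on }(t_j,R_j].
\]
The right side tends to zero. By continuity, $t_j=0$ for large $j$, and $Z_j(x_j)\to0$.

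\step{Step 4: derivatives.} By Step 3, on compact sets $u_j$ is eventually smooth, and $U_j:=(Du_j,W_j)\to(A,0)$ uniformly. Fix $\rho<1$ and let $x_j$ maximize $(\rho-|x|)|DU_j(x)|$ over $\overline{\mB}_\rho$. Suppose that the maximum is at least $2$ along a subsequence, and put $r_j=1/|DU_j(x_j)|$. The functions $V_j(z)=U_j(x_j+r_jz)$ come from rescaled solutions of \eqref{2.3}. They satisfy $|DV_j|\leq2$ on $\mB_1$ and $|DV_j(0)|=1$. By Lemma \ref{l1} their second derivatives are bounded on $\mB_{1/2}$. Since they converge uniformly to a constant, $DV_j(0)\to0$, a contradiction. Hence $DU_j$ is locally bounded. Lemma \ref{l1} now bounds $D^2U_j$ locally, and \eqref{5.2} follows by interpolation. \qed

\section{Stark Immersions and Singular $p$-Harmonic Limits.}\label{section6}

\subsection{Stark Immersions.}
Set $E_\infty u(x):=\lim_{r\to0}E_\infty(u,\mB_r(x))$. Following \cite{K1}, which adapts the Tightness of \cite{SS}, we say that $u$ is \emph{Stark} on $V$ if
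\beq\label{6.1}
\sup_{\{E_\infty u>E_\infty v\}}E_\infty u\ \leq\ \sup_{\{E_\infty v>E_\infty u\}}E_\infty v
\eeq
for all $v\in u+W^{1,\infty}_0(V)^N$. The sets are taken inside $V$, and $\sup\emptyset=0$.

\begin{theorem}\label{th3}
Let $\Om\sub\R^2$ be open and connected, and let $u\in C^1(\Om)^N$ be an immersion. The following are equivalent:
\begin{enumerate}
\item[(a)] $u$ is Stark on every open $V\subset\subset\Om$;
\item[(b)] $u$ is Absolutely Minimizing on $\Om$;
\item[(c)] $u$ is a $p$-Harmonic Limit on every smooth domain $V\subset\subset\Om$;
\item[(d)] $u$ is real analytic and solves \eqref{1.5} for some analytic $W:\Om\larrow\R$.
\end{enumerate}
\end{theorem}

For the Euclidean norm, \cite[Theorem 2.1]{K1} derives the tangential part of \eqref{1.4} from (b) under the assumption $u\in C^2$. For planar immersions, Theorem \ref{th3} removes that assumption and gives the normal part as well.

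\BPT{th3} (c)$\Rightarrow$(d) follows from Theorem \ref{th1} by exhausting $\Om$, since $DW$ is determined by $u$. If (d) holds, then $|Du|$ is a constant $c$. By \eqref{2.5}, the right side of \eqref{6.1} exceeds $c$ unless $v=u$, and (a) follows. If $E_\infty(v,V)<E_\infty(u,V)$, then \eqref{6.1} fails, so (a)$\Rightarrow$(b).

Assume (b), fix a smooth domain $V\subset\subset\Om$, and normalize so that $E_\infty(u,V)=1$. We begin with the construction of \cite{EY,KM}. Let $u_p$ be $p$-Harmonic in $V$ with the boundary values of $u$, and let $\Lambda_p=\|Du_p\|_{L^p(V)}$. Along a subsequence $u_p\to v$ uniformly, with $|Dv|\leq1$. The minimality of $u$ gives $\Lambda_p\to1$. We must show that $v=u$. We may assume that
\[
\Lambda_p^{-p}|Du_p|^p\,dx\wto\mu,\qquad\Lambda_p^{1-p}|Du_p|^{p-2}Du_p\,dx\wto F
\]
on $\overline V$, where $\mu$ is a probability measure and $|F|\leq\mu$. Testing with $u_p-u$ gives $\int Du:dF=1$. Hence $F=Du\,\mu$, and $|Du|=1$ on the support of $\mu$. Testing with $\phi$ and with $\eta(u_p-u)$ then gives
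\beq\label{6.2}
\int_{\overline V}Du:D\phi\,d\mu=0,\qquad\int_V(v-u)\cdot Du\,D\eta\,d\mu=0,
\eeq
for all $\phi\in C^1(\overline V)^N$ vanishing on $\p V$ and all $\eta\in C^1_c(V)$.

Take $\phi=t\gamma(d/t)\xi$, where $d$ is the distance to $\p V$, $\xi$ is a smooth map, and $\gamma$ has compact support with $\gamma(0)=0$, $\gamma'(0)=1$. Letting $t\to0$, we find that the normal derivative of $u$ vanishes $\mu$-a.e.\ on $\p V$. As $u$ is an immersion, $\mu(\p V)=0$.

Next fix $x_0\in V$ and let $A=Du(x_0)$. Near $x_0$ the symmetric part $a$ of $A^\top Du$ is uniformly positive definite. For small $r$ and $y$ near $x_0$, take $\phi=A\,D\Phi$ with $\Phi=(9r^2-|x-y|^2)_+^k$. If $k$ is large, then $a:D^2\Phi$ is non-negative outside $\mB_r(y)$, at least $cr^{2k-2}$ on $\mB_{2r}(y)\setminus\mB_r(y)$, and at least $-Cr^{2k-2}$ on $\mB_r(y)$. Hence
\[
\mu(\mB_{2r}(y))\ \leq\ C\mu(\mB_r(y)).
\]
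So the support of $\mu$ is open in $V$. Since $V$ is connected, the support contains $V$, and $|Du|\equiv1$.

Finally, let $v$ be differentiable at $x_0$ with $|Dv(x_0)|\leq1$, and put $Q=Dv(x_0)-A$. By the doubling inequality, the normalized blow-ups of $\mu$ at $x_0$ subconverge to a measure $\bar\mu\neq0$. The first identity in \eqref{6.2} gives $A\,D\bar\mu=0$, so $\bar\mu$ is a multiple of Lebesgue measure. It also allows us to subtract $(v-u)(x_0)$ in the second identity, which then gives $Q:A=0$ in the limit. Thus $1\geq|A+Q|^2=1+|Q|^2$. Hence $Dv=Du$ a.e., and $v=u$. \qed

\begin{example}\label{ex1}
Let $I\ni0$ be an open interval and $K\in C^0(I)$ with $|K|<\pi/4$. Consider on $I\times I$ the maps of \cite[Section 6]{K1},
\[
u(x,y)\ =\ \int_0^xe^{iK(t)}dt\ +\ i\int_0^ye^{iK(t)}dt.
\]
They are local $C^1$ diffeomorphisms with $|Du|^2=2$, and they solve \eqref{1.4} classically whenever $K\in C^1(I)$. \emph{They satisfy {\rm(a)--(d)} if and only if $K$ is affine.} Indeed, (d) requires $K$ to be analytic. With $\theta=K(x)-K(y)$, the equation $\De u+Du\,DW=0$ reads
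\[
W_x=K'(x)\tan\theta+K'(y)\sec\theta,\qquad W_y=-K'(x)\sec\theta-K'(y)\tan\theta.
\]
It is solvable if and only if
\[
K''(x)+K''(y)+\big(K'(x)^2-K'(y)^2\big)\tan\theta\ =\ 0.
\]
On the diagonal this gives $K''=0$, and conversely every affine $K$ satisfies it. So Stark immersions of planar domains are $\infty$-Harmonic, but analytic $\infty$-Harmonic immersions need not be Stark. Non-minimizing smooth solutions of \eqref{1.4} were found earlier in \cite{KS}.
\end{example}

\subsection{Singular $p$-Harmonic Limits.}
The next two examples show that Theorem \ref{th1} cannot hold on all of $\Om$.

\begin{example}\label{ex2}
For an integer $k\geq2$, let $u=k^{-1}re^{ik\theta}$ on $\mB_1$, in polar coordinates. Then $|Du|$ and $Ju$ are positive constants off the origin, and $\Div(r^{k^2-1}Du)=0$. Identity \eqref{2.5}, with the weight $r^{k^2-1}$, shows that $u$ is the only minimizer of $E_\infty(\cdot,\mB_1)$ with its boundary values. Hence it is a $p$-Harmonic Limit. It is not differentiable at the origin, and $\Om_2=\mB_1\setminus\{0\}$. Letting $k\to\infty$ shows that Theorem \ref{th2} fails for $A=0$.
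\end{example}

\begin{example}\label{ex3}
Let $\xi\neq0$ and let $u=(|x|^{4/3}-|y|^{4/3})\xi$ be Aronsson's solution \cite{A2}. It is a $p$-Harmonic Limit on every disc, by \cite{BDM,J}. Away from the origin it is differentiable with rank one. It is not $C^2$ near the axes, and $|Du|$ is not constant on any open set. So the rank hypothesis cannot be lowered in Theorem \ref{th1} or in Theorem \ref{th2}.
\end{example}

\begin{remark}
Theorem \ref{th1} concerns $p$-Harmonic Limits. It makes no assertion about arbitrary Lipschitz Absolute Minimizers, nor about an equation on $\Om\setminus\Om_2$. The proof uses the dimension of the domain through the two Airy functions and through the estimates on circles. We do not know whether Theorem \ref{th2} holds for injective linear maps on $\R^n$ when $n\geq3$.
\end{remark}

\end{document}
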